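\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{Edge correlations in the two-dimensional minimal spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study long-range correlations in the minimal spanning tree of $\ZZ^2$ with i.i.d.\ edge labels. We prove that on every large scale $r$, edges are negatively correlated on average, with covariance of order $-r^{-4}$, as in the uniform spanning tree. This is the result of a cancellation: for general local observables of the labeled tree, we show that the optimal rate of decay is $r^{-2}$ times the critical four-arm probability, which is larger by a power of $r$. We also prove that smooth edge counts on scale $n$ have variance of order $\log n$ and are asymptotically Gaussian.
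\end{abstract}

\section{Introduction}

This paper is about the minimal spanning tree (MST) of the square lattice, and about how the presence of one edge affects the presence of another one far away. For the uniform spanning tree (UST) the answer is classical. By the transfer-current theorem of Burton and Pemantle \cite{BP}, the covariance of two distinct edges is minus the square of an electrical current. It is never positive, and on $\ZZ^2$ it decays like the inverse fourth power of the distance, or faster in exceptional directions.

Much less is known for the MST. Lyons, Peres and Schramm \cite[Section 5]{LPS} found a finite multigraph on which two edges are positively correlated, so no general principle fixes the sign. Negative correlation was recently established on complete graphs, where symmetry leaves only two kinds of pairs. Tang and Zhang \cite{TZ} proved it for non-adjacent edges in large complete graphs, and Gupta \cite{Gupta} in all cases. On lattices, one knows that the tail $\sigma$-field is trivial \cite{LPS}, that the total weight obeys a central limit theorem with an explicit rate \cite{CS}, and that planar scaling limits exist, at least along subsequences \cite{ABNW,GPS}. These results give neither the sign nor the order of the covariance of two distant edges, and we are not aware of earlier work that does.

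The natural tool for this question is near-critical percolation. Kruskal's algorithm builds the MST by following the percolation clusters as the parameter increases, and distant edges interact when large clusters merge. Two effects then compete. Edges joining the same pair of clusters exclude each other. On the other hand, an environment that is poor in cheap paths favors both edges at once.

We show that in the plane the first effect wins on average, on every scale, and that the exponent is $4$, the same as for the UST (Theorem~\ref{thm:neg}). The number of tree edges in a smooth window therefore fluctuates very little (Theorem~\ref{thm:var}). The exponent $4$ is not the mixing exponent of the model. In Theorem~\ref{thm:point} we find the exact rate at which the labeled tree decorrelates, and this rate is polynomially slower.

\subsection{The minimal spanning tree}

Attach independent uniform $[0,1]$ labels $(t_e)$ to the nearest-neighbor edges of $\ZZ^2$. An edge is \emph{$p$-open} if $t_e<p$ and \emph{$p$-closed} otherwise. A dual edge has the status of the edge it crosses. The MST is
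\[
T=\{e:\text{ no $t_e$-open path joins the endpoints of } e\},
\]
and we put $\eta_e=\ind\{e\in T\}$. Almost surely $T$ is a spanning tree \cite{CCN,AM}. It is the edgewise limit of the minimum-weight spanning trees $T_\Lambda$ of boxes $\Lambda\uparrow\ZZ^2$ \cite[Proposition 3.1]{LPS}.

We identify each edge with its midpoint, write $|\cdot|$ and $\|\cdot\|$ for the Euclidean and supremum norms, and let $B(x,n)=\{y:\|y-x\|\le n\}$. For $1\le m<n$, let $A^p(x;m,n)$ be the event that the annulus $B(x,n)\setminus B(x,m)$ is crossed by two $p$-open paths that are not joined by a $p$-open path in the annulus. This is the alternating four-arm event. For $n\le m$ we take it to be the whole space. Set
\[
\pi^p(m,n)=\PP(A^p(0;m,n)),\qquad \pi(m,n)=\pi^{1/2}(m,n),\qquad \pi(n)=\pi(2,n).
\]

\subsection{Main results}

Fix a smooth non-increasing function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $n\le N$, the weight
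\[
w_{n,N}(x)=\chi(|x|/N)-\chi(|x|/n)
\]
is non-negative and supported in $\{n\le |x|\le 2N\}$.

\begin{thm}\label{thm:neg}
There are constants $c,C,K_0>0$ such that for every edge $e$, all $n\ge1$ and all $N\ge K_0n$,
\begin{equation}\label{eq:neg}
-C\log\frac Nn\le\sum_f w_{n,N}(f-e)\,|f-e|^2\Cov(\eta_e,\eta_f)\le -c\log\frac Nn .
\end{equation}
\end{thm}

The sum of $w_{n,N}(f-e)|f-e|^{-2}$ over $f$ is of order $\log(N/n)$. So the theorem says that, in every annulus of large enough aspect ratio, the average of $|f-e|^4\Cov(\eta_e,\eta_f)$ lies between two negative constants.

The next theorem describes the fluctuations of the edge counts
\[
X_n(\varphi)=\sum_e\varphi(e/n)\eta_e,\qquad \varphi\in C_c^\infty(\RR^2).
\]

\begin{thm}\label{thm:var}
There is a function $V:[1,\infty)\to\RR$ with $V(1)=0$ and
\begin{equation}\label{eq:V}
c\log\frac Nn-C\le V(N)-V(n)\le C\log\frac Nn+C\qquad(1\le n\le N)
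\end{equation}
such that, for every $\varphi\in C_c^\infty(\RR^2)$,
\begin{equation}\label{eq:var}
\Var X_n(\varphi)=V(n)\int|\nabla\varphi|^2+O_\varphi(1).
\end{equation}
Moreover, $(X_n(\varphi)-\EE X_n(\varphi))/\sqrt{V(n)}$ converges in law to a centered Gaussian variable with variance $\int|\nabla\varphi|^2$.
\end{thm}

Our last result involves no averaging. An \emph{observable of range $m$} is a measurable function of $(t_e,\eta_e)_{e\in B(0,m)}$ with values in $[-1,1]$. We write $G_x$ for the translate of $G$ by $x\in\ZZ^2$.

\begin{thm}\label{thm:point}
For all observables $F,G$ of range $m$ and all $x\neq0$,
\begin{equation}\label{eq:pointup}
|\Cov(F,G_x)|\le C_m\,|x|^{-2}\pi(|x|).
\end{equation}
This rate is attained: there is $p_0>0$ such that for all sufficiently distant edges $e,f$,
\begin{equation}\label{eq:pointlow}
\Cov\big(\eta_e,\ \eta_f\ind\{t_f<p_0\}\big)\le -c\,|e-f|^{-2}\pi(|e-f|).
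\end{equation}
\end{thm}

\begin{remark}
By \eqref{eq:apriori} below, $r^{-2}\pi(r)$ lies between $cr^{-4+\delta}$ and $Cr^{-3-\delta}$ for some $\delta>0$. With the four-arm exponent $5/4$, established for the triangular lattice in \cite{SW}, it reads $r^{-13/4+o(1)}$. We do not use this value.
\end{remark}

\begin{remark}
Theorem~\ref{thm:neg} is a statement about averages. We do not prove that $\Cov(\eta_e,\eta_f)<0$ for each individual pair of distant edges. For a single pair, our results are \eqref{eq:pointup} and \eqref{eq:pointlow}.
\end{remark}

\subsection{Notation}

The constants $c,C$ are positive and finite, and may change from line to line. They may depend on fixed test functions, but never on a scale or on $p$. We write $a\asymp b$ if $c\le a/b\le C$. Radii and centers of boxes are rounded when necessary, which affects only constants.

For a signed measure $\mu$ on vertices and edges, $\mu(x)$ is the mass at $x$, $|\mu|$ is the total variation measure, and $\|\mu\|$ is the total mass of $|\mu|$. The unit mass at $x$ is $\delta_x$.

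\subsection{Outline of the paper}

Section~\ref{sec:tools} lists the percolation estimates that we need and uses them to bound the influence of a box on a distant edge.

Theorems~\ref{thm:neg} and~\ref{thm:var} are proved together in Section~\ref{sec:main}. We first pair each tree edge with a vertex, using a version of the elder rule from persistent homology \cite{EH}. This writes the tree, minus the counting measure on $\ZZ^2$, as a sum of dipoles, with a bounded expected number of dipoles of each scale in a box of that scale. The counting estimate adapts the disjoint-crossing bounds of Aizenman, Burchard, Newman and Wilson \cite{ABNW}.

In Section~\ref{sec:lower} we show that every scale contributes a positive amount to the variance. Given the order in which clusters merge, each tree edge is uniform among the edges between its two clusters. It is thus enough to build, on each scale, two clusters that touch in distant places and merge inside the critical window. We do this with four-arm edges and Kesten's scaling relation, in the way that outlets of invasion percolation are built on each scale by Damron, Hanson and Sosoe \cite[Sections 3.1 and 4.1]{DHS}; see also \cite{DSV}.

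In Section~\ref{sec:upper} we show that no scale contributes more than a constant. The cancellation comes from a conservation law: resampling a box moves tree edges but does not change their number. The edges that move have a summable first moment because the four-arm exponent exceeds $1$. Section~\ref{sec:end} combines the two bounds, and Section~\ref{sec:point} proves Theorem~\ref{thm:point}.

\section{Tools from near-critical percolation}\label{sec:tools}

Fix a small $\epsilon_0>0$. For $p>1/2$, the correlation length $L(p)$ is the least $n\ge1$ for which $B(0,n)$ has a $p$-open left-right crossing with probability at least $1-\epsilon_0$. For $p<1/2$ we set $L(p)=L(1-p)$, and $L(1/2)=\infty$. The following facts are standard. Unless another source is given, they are due to Kesten \cite{Kesten}; we also cite the exposition \cite{Nolin}, whose arguments apply to bond percolation on $\ZZ^2$.

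\begin{itemize}
\item For $m\le k\le n$ one has $\pi(m,n)\asymp\pi(m,k)\pi(k,n)$. There is $\delta\in(0,1)$ such that
\begin{equation}\label{eq:apriori}
c(m/n)^{2-\delta}\le\pi(m,n)\le C(m/n)^{1+\delta}.
\end{equation}
The lower bound follows from the five-arm exponent \cite[Theorem 24]{Nolin} and Reimer's inequality. The upper bound is due to Garban \cite[Lemma B.1]{SS}; see also \cite{vdBN}.

\item For $m\le n\le L(p)$, one has $\pi^p(m,n)\asymp\pi(m,n)$ \cite[Theorem 27]{Nolin}. For all $n$,
\begin{equation}\label{eq:exp}
\pi^p(n/2,n)\le Ce^{-cn/L(p)},
\end{equation}
because either the open or the closed dual crossing is subcritical.

\item Kesten's relation \cite[Proposition 34]{Nolin} states that $|p-1/2|\,L(p)^2\pi(L(p))\asymp1$. By \eqref{eq:apriori}, $r^2\pi(r)$ is increasing up to constants. Hence $\{p:L(p)\ge r\}$ has length at most $C/(r^2\pi(r))$, and for a small $c_0>0$ it contains the interval
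\[
W_r=\Big[\frac12-\frac{c_0}{r^2\pi(r)},\ \frac12\Big]\subset\Big[\frac14,\frac12\Big].
\]

\item By the Russo--Seymour--Welsh (RSW) theorem and the van den Berg--Kesten inequality, the probability that $B(x,3m)\setminus B(x,m)$ has $k$ edge-disjoint $\frac12$-open crossings is at most $e^{-ck}$. The same holds for $\frac12$-closed dual crossings.

\item Write $e\parallel_pf$ if, after $e$ and $f$ are deleted, the endpoints of $e$ lie in different $p$-open clusters and $f$ joins the same two clusters. With $r=\|e-f\|$, let $\mathcal G_p(e,f)$ be the event that $e\parallel_pf$ and both clusters lie in $B(e,4r)$. There is $r_0$ such that
\begin{equation}\label{eq:glue}
\PP(\mathcal G_p(e,f))\ge c\,\pi(r)^2\qquad(r\ge r_0,\ p\in W_r).
\end{equation}
This is the usual gluing construction. Ask for four alternating, well-separated arms from each of $e$ and $f$ to distance $r/10$, with prescribed landing zones. By arm separation \cite[Theorem 11]{Nolin}, this has probability at least $c\pi(r)^2$. Using disjoint corridors, join the two open arms of $e$ to those of $f$, and join the two closed arms lying between these connections to each other. Join the remaining two closed arms to a closed dual circuit in $B(e,4r)\setminus B(e,3r)$. By RSW and the generalized FKG inequality \cite[Lemma 13]{Nolin}, these extensions cost a constant factor. The circuit confines the two open clusters, and its chord through the duals of $e$ and $f$ separates them.
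\end{itemize}

We record two consequences.

\begin{lma}\label{lma:arms}
For all $p$ and $1\le m\le n$,
\[
\pi^p(m,n)\le C\pi(m,n)\qquad\text{and}\qquad\int_0^1\pi^p(2,n)\,dp\le Cn^{-2}.
\]
\end{lma}

\begin{proof}
Let $k=\min\{n,\max\{m,L(p)\}\}$. Then
\begin{equation}\label{eq:k}
\pi^p(m,n)\le C\pi(m,k)e^{-cn/k}.
\end{equation}
Indeed, $\pi^p(m,n)\le\pi^p(m,k)\le C\pi(m,k)$ in all cases. If $n>2k$, then $k\ge L(p)$, and independence gives the extra factor \eqref{eq:exp}. Since $e^{-cn/k}\le C\pi(k,n)$, the first claim follows.

For the second, take $m=2$ and split the integral according to the dyadic scale of $k$. The values of $p$ with $k\in[u,2u)$ have measure at most $C/(u^2\pi(u))$. By \eqref{eq:k}, they contribute at most $Cu^{-2}e^{-cn/u}$. The sum over dyadic $u\le n$ is at most $Cn^{-2}$.
\end{proof}

\begin{lma}\label{lma:infl}
Let $Q=B(z,\ell)$ with $\ell\ge1$, and let $e$ be an edge with $r=\|e-z\|\ge4\ell$. There is an event, determined by the labels outside $Q$ and of probability at most $Cr^{-2}\pi(\ell,r)$, on whose complement $\eta_e$ does not depend on the labels in $Q$.
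\end{lma}

\begin{proof}
Suppose that two choices of the labels in $Q$ give different values of $\eta_e$. Delete $e$ and the edges of $Q$. The endpoints of $e$ then lie in different $t_e$-open clusters, and both clusters reach $Q$. Hence
\[
A^{t_e}(e;2,r/4)\cap A^{t_e}(z;\ell+1,r/2)
\]
occurs. The two annuli are disjoint, and they avoid $e$ and $Q$. So this event has probability $\int_0^1\pi^p(2,r/4)\,\pi^p(\ell+1,r/2)\,dp$, and Lemma~\ref{lma:arms} gives the bound.
\end{proof}

\section{Proof of Theorems~\ref{thm:neg} and~\ref{thm:var}}\label{sec:main}

\subsection{Pairing edges with vertices}

In this section a \emph{cluster} is the vertex set of a $p$-open cluster for some $p$, called its level. Any two clusters are nested or disjoint. The \emph{sides} of an edge $e\in T$ are the $t_e$-open clusters of its two endpoints. They are distinct, and by uniqueness of the infinite cluster, almost surely at least one of them is finite. A finite cluster with more than one vertex is the union of the two sides of the tree edge of largest label inside it. We call these its \emph{parts}.

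The \emph{size} of a cluster is one plus its diameter in the supremum norm. Of the two sides of an edge, the one of smaller size is \emph{junior} and the other is \emph{senior}. In case of a tie, the junior side is the one containing the lexicographically first vertex of their union. The \emph{root} of a finite cluster is defined recursively: the root of $\{x\}$ is $x$, and the root of a larger cluster is the root of its senior part.

For $e\in T$, let $s(e)$ and $y(e)$ be the size and the root of its junior side. These definitions commute with translations, and $\|y(e)-e\|\le s(e)$.

\begin{lma}\label{lma:pair}
The following hold.
\begin{enumerate}
\item Almost surely, $e\mapsto y(e)$ is a bijection from $T$ to $\ZZ^2$.
\item For $\ell\ge1$, the event $\{e\in T,\ s(e)\le\ell\}$, and on this event the values of $s(e)$ and $y(e)$, are determined by the labels in $B(e,2\ell)$.
\item For every $a\ge1$ there are $c,C$ such that, for all $\ell\ge1$, all $k\ge1$ and all boxes $Q$ of radius $a\ell$,
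\[
\PP\big(\#\{e\in T: s(e)\ge\ell,\text{ and } e\in Q\text{ or }y(e)\in Q\}\ge k\big)\le Ce^{-ck}.
\]
\end{enumerate}
\end{lma}

\begin{proof}
\emph{Item 1.} Fix a vertex $y$. Its $\frac12$-open cluster is finite, so its $p$-open cluster is finite for some rational $p>1/2$. By RSW there are infinitely many disjoint $\frac12$-open circuits around $y$, and the infinite $p$-open cluster contains one of them. A finite cluster of level larger than $p$ cannot meet this circuit. So $y$ belongs to finitely many finite clusters, and there is a largest cluster $D$ with root $y$.

The edge $e$ of least label leaving $D$ belongs to $T$ and has $D$ as a side. By maximality this side is junior, so $y=y(e)$. Conversely, if $y=y(e')$, then no cluster strictly containing the junior side of $e'$ has root $y$. That side is therefore $D$, and $e'=e$.

\smallskip
\emph{Item 2.} For each endpoint of $e$, the labels in $B(e,2\ell)$ determine whether its $t_e$-open cluster has size at most $\ell$. If it does, they also determine the cluster and its root. This information suffices.

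\smallskip
\emph{Item 3.} We first show that the maximal number of pairwise disjoint clusters of size at least $\ell$ meeting $Q$, at arbitrary levels, has an exponential tail. For bounded $\ell$ this number is bounded. Otherwise cover $Q$ by a bounded number of boxes $B(z,m)$ with $m=\lfloor\ell/10\rfloor$. Each of the clusters crosses one of the annuli $B(z,3m)\setminus B(z,m)$.

Disjoint clusters of level at most $1/2$ give disjoint $\frac12$-open crossings. A cluster of level larger than $1/2$ is a union of $\frac12$-open clusters. If $k\ge2$ disjoint clusters of this second kind cross the annulus, choose a crossing in each. These crossings cut the annulus into $k$ sectors, and no $\frac12$-open path joins two of them. By duality each sector contains a $\frac12$-closed dual crossing, and these are edge-disjoint. The bound on disjoint crossings in Section~\ref{sec:tools} now gives the exponential tail.

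It remains to produce disjoint clusters from the edges being counted. We claim that among the $2k$ sides of any $k\ge1$ tree edges, some $k+1$ are pairwise disjoint. Let $D,D'$ be the sides of the edge with the largest label. Every other edge has both of its sides in $D$, both in $D'$, or both outside $D\cup D'$. Let $k_1,k_2,k_3$ be the numbers of edges of the three types. By induction we find $k_1+1$ disjoint sides in $D$, taking $D$ itself if $k_1=0$. Likewise we find $k_2+1$ in $D'$, and at least $k_3$ outside $D\cup D'$. This proves the claim and handles the edges $e\in Q$, after enlarging $Q$ by one unit.

Finally, if $y=y(e)\in Q$ and $s(e)\ge\ell$, let $D_y$ be the smallest cluster with root $y$ and size at least $\ell$. Suppose that $D_y\subsetneq D_{y'}$. Then $D_y$ lies in a part of $D_{y'}$, so the senior part of $D_{y'}$ has size at least $\ell$. This contradicts the minimality of $D_{y'}$. Hence the clusters $D_y$ are pairwise disjoint.
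\end{proof}

For $j\ge0$, define the random signed measures
\[
\mu_j=\sum_{e\in T:\ 2^j\le s(e)<2^{j+1}}\big(\delta_e-\delta_{y(e)}\big),\qquad \nu_j=\sum_{i\ge j}\mu_i .
\]
Their masses at single points lie in $\{-1,0,1\}$. By item 1,
\begin{equation}\label{eq:nu0}
\nu_0=\sum_e\eta_e\delta_e-\sum_{y\in\ZZ^2}\delta_y,
\end{equation}
so $\nu_0$ has the same covariances as $\eta$. By item 3, the total variation of $\nu_j$ in a box of radius $a2^j$ has moments of all orders bounded uniformly in $j$. For the rest of the section we write $J=\lfloor\log_2n\rfloor$.

\subsection{Proof of the lower bound}\label{sec:lower}

\begin{prop}\label{prop:lower}
Let $\varphi\in C_c^\infty(\RR^2)$ be non-zero. For all $n\ge1$ and $0\le i\le J$,
\[
\Var\int\varphi(x/n)\,\nu_i(dx)\ge c(J-i)-C.
\]
\end{prop}

\begin{proof}
Put $\psi=\varphi(\cdot/n)$. We work first in a finite box $\Lambda$, where sides, sizes and roots are defined in the same way. Let
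\[
X_\Lambda=\sum_{e\in T_\Lambda:\ s(e)\ge2^i}\psi(e)+\sum_{e\in T_\Lambda:\ s(e)<2^i}\psi(y(e)).
\]
By item 2 of Lemma~\ref{lma:pair} and \eqref{eq:nu0}, as $\Lambda\uparrow\ZZ^2$ this converges almost surely and boundedly to $\int\psi\,d\nu_i$ plus a constant.

For $e\in T_\Lambda$, let $\Gamma(e)$ be the set of edges of $\Lambda$ joining the two sides of $e$. These sets partition the edges of $\Lambda$. Let $\mathcal D$ be the sequence of partitions of $\Lambda$ into $p$-open clusters, listed as $p$ increases. It determines all sizes and roots, and the sets $\Gamma(e)$ in their order of appearance $\Gamma_1,\Gamma_2,\ldots$ For each possible value of $\mathcal D$, the event that this value is taken is exactly
\[
\Big\{\min_{g\in\Gamma_1}t_g<\min_{g\in\Gamma_2}t_g<\cdots\Big\}.
\]
This event is invariant under permuting the labels inside each $\Gamma_h$. So, given $\mathcal D$, the tree edges are independent and uniform on their sets $\Gamma_h$, while the second sum in $X_\Lambda$ is constant. Summing the conditional variances gives
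\begin{equation}\label{eq:condvar}
\Var X_\Lambda\ge\frac12\sum_{e,f}(\psi(e)-\psi(f))^2\,
\EE\left[\frac{\ind\{e\in T_\Lambda,\ s(e)\ge2^i,\ f\in\Gamma(e)\}}{|\Gamma(e)|}\right].
\end{equation}

Fix $e,f$ with $r=\|e-f\|\ge r_0+2^i$, and take $\Lambda\supset B(e,5r)$. We show that the expectation in \eqref{eq:condvar} is at least $cr^{-4}$. For $p\in W_r$, write $\mathcal G_p=\mathcal G_p(e,f)$. On this event, let $\Gamma^p$ be the set of all edges joining its two clusters, including $e$ and $f$. Neither $\mathcal G_p$ nor $\Gamma^p$ depends on $t_e$ or $t_f$. If $t_e=p$, $t_f\ge p$ and $\mathcal G_p$ occurs, then the event in \eqref{eq:condvar} occurs, with $\Gamma(e)=\Gamma^p$. So the expectation is at least
\begin{equation}\label{eq:int}
\frac12\int_{W_r}\EE\big[\ind_{\mathcal G_p}/|\Gamma^p|\big]\,dp.
\end{equation}

On $\mathcal G_p$ both clusters have diameter at least $r-1$, so there are four arms around each $g\in\Gamma^p$. If $g$ is at distance at least $r/10$ from both $e$ and $f$, three disjoint annuli and Lemma~\ref{lma:arms} give
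\[
\PP(\mathcal G_p,\ g\in\Gamma^p)\le C\pi(r)^3.
\]
Only $Cr^2$ such edges lie in $B(e,4r)$. If $\rho=\|g-e\|<r/10$, the events $A^p(e;2,\rho/3)$, $A^p(g;2,\rho/3)$, $A^p(e;2\rho+2,r/3)$ and $A^p(f;2,r/3)$ all occur, in disjoint annuli. By quasimultiplicativity,
\[
\PP(\mathcal G_p,\ g\in\Gamma^p)\le C\pi(\rho)\pi(r)^2.
\]
The same bound holds near $f$. By \eqref{eq:apriori}, $\sum_{\rho\le r}\rho\,\pi(\rho)\le Cr^2\pi(r)$, and we conclude that
\[
\EE\big[|\Gamma^p|\ind_{\mathcal G_p}\big]\le Cr^2\pi(r)^3.
\]
The Cauchy--Schwarz inequality and \eqref{eq:glue} now give
\[
\EE\big[\ind_{\mathcal G_p}/|\Gamma^p|\big]\ge\frac{\PP(\mathcal G_p)^2}{\EE[|\Gamma^p|\ind_{\mathcal G_p}]}\ge c\,\frac{\pi(r)}{r^2}.
\]
Since $W_r$ has length $c_0/(r^2\pi(r))$, the quantity \eqref{eq:int} is at least $cr^{-4}$.

Letting $\Lambda\uparrow\ZZ^2$, we obtain
\[
\Var\int\psi\,d\nu_i\ge c\sum_{e,f:\ \|e-f\|\ge r_0+2^i}\frac{(\psi(e)-\psi(f))^2}{\|e-f\|^4}.
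\]
Choose a ball on which $\nabla\varphi$ stays close to a fixed non-zero vector $v$. Restrict $e/n$ to the concentric ball of half the radius, and $f-e$ to a fixed narrow cone around $v$, with $\|f-e\|\le\epsilon n$ for a small fixed $\epsilon$. Then $|\psi(e)-\psi(f)|\ge c\|e-f\|/n$. Apart from a bounded number of exceptions, each dyadic range of $\|e-f\|$ between $2^i$ and $n$ contributes at least a constant to the sum.
\end{proof}

\subsection{Proof of the upper bound}\label{sec:upper}

Let $K\in C_c^\infty(\RR^2\times\RR^2)$ satisfy $K(x,x')=K(x',x)$. Let $H(x,x')$ be the $2\times2$ matrix with entries $\partial_{x_a}\partial_{x'_b}K(x,x')$, and set
\[
\bar H=\int_{\RR^2}H(w,w)\,dw .
\]
This matrix is symmetric. For random signed measures $\alpha,\beta$, put
\[
[\alpha,\beta]=\sum_{x,x'}K(x/n,x'/n)\Cov(\alpha(x),\beta(x')),
\]
where $x,x'$ range over vertices and edges. We write $\langle\cdot,\cdot\rangle$ for the entrywise inner product of matrices.

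\begin{prop}\label{prop:upper}
There is a bounded sequence of $2\times2$ matrices $(M_j)_{j\ge0}$, not depending on $K$ or $n$, such that uniformly in $n\ge1$ and $0\le i\le J$,
\[
[\nu_i,\nu_i]=\sum_{j=i}^{J-1}\langle\bar H,M_j\rangle+O_K(1).
\]
\end{prop}

\begin{proof}
By item 3 of Lemma~\ref{lma:pair}, $[\nu_J,\nu_J]=O_K(1)$. By the symmetry of $K$,
\[
[\nu_j,\nu_j]-[\nu_{j+1},\nu_{j+1}]=[\mu_j,\beta],\qquad\text{where }\beta=\nu_j+\nu_{j+1}.
\]
So it suffices to prove that for $j<J$ and $\ell=2^j$,
\begin{equation}\label{eq:onescale}
[\mu_j,\beta]=\langle\bar H,M_j\rangle+O_K\big((\ell/n)^\delta\big).
\end{equation}

\medskip\noindent{\bf Step 1.} Resampling a box. Tile the plane by half-open squares of side $\ell$ with corners in $\ell\ZZ^2$. For such a square $S$, with center $z$, let $\mu_S$ be the part of the sum defining $\mu_j$ that comes from the edges $e\in S$. It has total mass zero and is supported in $B(z,3\ell)$. By Lemma~\ref{lma:pair}, it is determined by the labels in $Q=B(z,5\ell)$, and $\|\mu_S\|$ has uniformly bounded moments.

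Resample the labels in $Q$ independently, mark the resulting objects with a prime, and put $\kappa_S=\beta-\beta'$. Since $\beta'$ has the law of $\beta$ and is independent of $\mu_S$,
\begin{equation}\label{eq:resample}
[\mu_j,\beta]=\sum_S\EE\iint K(x/n,x'/n)\,\mu_S(dx)\,\kappa_S(dx').
\end{equation}

We claim that $\kappa_S$ has finite support and total mass zero. If the label of one edge $g$ is lowered, the new tree is contained in $T\cup\{g\}$. As both are spanning trees, they are equal or differ by exchanging $g$ for one other edge. Changing the labels in $Q$ one at a time, we see that $\nu_0-\nu_0'$ has finite support and mass zero. For $h\le j$, the difference $\mu_h-\mu_h'$ is a finite sum of terms of mass zero, and by item 2 of Lemma~\ref{lma:pair} it vanishes outside $B(z,11\ell)$. Since $\beta=2\nu_0-2\sum_{h<j}\mu_h-\mu_j$, the claim follows. We also see that outside $B(z,20\ell)$, the measure $\kappa_S$ lives on edges, with $\kappa_S(e)=2(\eta_e-\eta_e')$.

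\medskip\noindent{\bf Step 2.} The size of $\kappa_S$. Item 3 of Lemma~\ref{lma:pair} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:near}
\EE\big[\|\mu_S\|\,|\kappa_S|(B(z,20\ell))\big]\le C.
\end{equation}
For $e\notin B(z,20\ell)$, the inequality $\eta_e\ne\eta_e'$ implies the event of Lemma~\ref{lma:infl}, which is independent of $\mu_S$. Summing over $e$, we get for $R\ge20\ell$
\begin{equation}\label{eq:far}
\EE\big[\|\mu_S\|\,|\kappa_S|\big(B(z,2R)\setminus B(z,R)\big)\big]\le C\pi(\ell,R)\le C(\ell/R)^{1+\delta}.
\end{equation}
It follows that $\EE\big[\|\mu_S\|\int\|x'-z\|\,|\kappa_S|(dx')\big]\le C\ell$. Therefore the matrices
\[
M_j=\ell^{-2}\,\EE\iint(x-z)(x'-z)^{\mathsf T}\,\mu_S(dx)\,\kappa_S(dx')
\]
are well defined and bounded in $j$. By translation invariance they do not depend on $S$.

\medskip\noindent{\bf Step 3.} Expanding the kernel. Both measures in \eqref{eq:resample} have mass zero, so we may replace $K(x/n,x'/n)$ by the double difference
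\[
K\Big(\frac xn,\frac{x'}n\Big)-K\Big(\frac zn,\frac{x'}n\Big)-K\Big(\frac xn,\frac zn\Big)+K\Big(\frac zn,\frac zn\Big).
\]
The matrix $H$ is bounded and Lipschitz. Hence for $x\in B(z,3\ell)$ and $\rho=\|x'-z\|$, this difference equals
\[
n^{-2}(x-z)^{\mathsf T}H(z/n,z/n)(x'-z)+O_K\Big(\frac{\ell\rho}{n^2}\min\Big\{1,\frac{\ell+\rho}n\Big\}\Big).
\]
The first term contributes $(\ell/n)^2\langle H(z/n,z/n),M_j\rangle$ to the summand in \eqref{eq:resample}. By \eqref{eq:near} and \eqref{eq:far}, the error contributes at most
\[
\frac{C\ell}{n^2}\sum_{R\in\{\ell,2\ell,4\ell,\ldots\}}R\,\min\Big\{1,\frac Rn\Big\}\Big(\frac\ell R\Big)^{1+\delta}\le C\Big(\frac\ell n\Big)^{2+\delta}.
\]
As $K$ has compact support, only $O_K((n/\ell)^2)$ squares contribute. The main terms form a Riemann sum for $\langle\bar H,M_j\rangle$, with error $O_K(\ell/n)$. This proves \eqref{eq:onescale}.
\end{proof}

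\subsection{Conclusion of the proofs}\label{sec:end}

Define
\[
V(n)=\frac12\sum_{j=0}^{J-1}\tr M_j .
\]
The upper bound in \eqref{eq:V} holds because $(M_j)$ is bounded. For the lower bound, take $K(x,x')=\varphi(x)\varphi(x')$ with $\varphi$ radial and non-zero. Then $\bar H=\frac12\big(\int|\nabla\varphi|^2\big)I$, and Proposition~\ref{prop:upper} becomes
\[
\Var\int\varphi(x/n)\,\nu_i(dx)=\big(V(n)-V(2^i)\big)\int|\nabla\varphi|^2+O(1).
\]
Proposition~\ref{prop:lower} gives $V(n)-V(2^i)\ge c(J-i)-C$. Since $V$ is constant on each interval $[2^i,2^{i+1})$, this proves \eqref{eq:V}.

Now let $K$ be general and $i=0$. By \eqref{eq:nu0} and the symmetry of the lattice, $[\nu_0,\nu_0]$ is unchanged when both arguments of $K$ are rotated by a right angle. This operation conjugates $\bar H$ by the rotation, and the average of $\bar H$ and its conjugate is $\frac12(\tr\bar H)I$. Averaging Proposition~\ref{prop:upper} over the two kernels yields
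\begin{equation}\label{eq:master}
\sum_{e,f}K(e/n,f/n)\Cov(\eta_e,\eta_f)=V(n)\tr\bar H+O_K(1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
Fix a non-negative $\rho\in C_c^\infty(\RR^2)$ with integral $1$, and take
\[
K(x,x')=\tfrac12\big(\rho(x)+\rho(x')\big)\,|x-x'|^2\,\chi(|x-x'|).
\]
Here $\tr\bar H=-4$. The sum
\[
\Sigma(n)=\sum_f\chi(|f-e|/n)\,|f-e|^2\Cov(\eta_e,\eta_f)
\]
is the same for all edges $e$. So the left side of \eqref{eq:master} equals
\[
n^{-2}\,\Sigma(n)\sum_e\rho(e/n)=\big(2+O(1/n)\big)\Sigma(n).
\]
Since $V(n)=O(1+\log n)$, we get $\Sigma(n)=-2V(n)+O(1)$. The sum in \eqref{eq:neg} is therefore
\[
\Sigma(N)-\Sigma(n)=-2\big(V(N)-V(n)\big)+O(1),
\]
and the theorem follows from \eqref{eq:V} when $K_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Formula \eqref{eq:var} is \eqref{eq:master} with $K(x,x')=\varphi(x)\varphi(x')$. For the central limit theorem, assume $\varphi\ne0$, put $\psi=\varphi(\cdot/n)$, and choose $i$ with $2^i\asymp n/\log^2n$. By Proposition~\ref{prop:upper}, $\int\psi\,d\nu_i$ has variance $O(\log\log n)$. So it is enough to treat
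\[
Y=\sum_{j<i}\int\psi\,d\mu_j,
\]
whose variance is $(1+o(1))V(n)\int|\nabla\varphi|^2$.

Tile the plane by squares $U$ of side $2^i$, and let $Y_U$ be the centered contribution to $Y$ of the edges in $U$. Only $O((n/2^i)^2)$ of these are non-zero. By item 2 of Lemma~\ref{lma:pair}, they have a dependency graph of bounded degree.

For $j<i$, the square $U$ contains $4^{i-j}$ squares $S$ of side $2^j$. Each variable $\int\psi\,d\mu_S$ has $L^3$ norm at most $C2^j/n$, and these variables split into a bounded number of independent families. By the Marcinkiewicz--Zygmund inequality, their centered sum has $L^3$ norm at most $C2^i/n$. Summing over $j$, the $L^3$ norm of $Y_U$ is at most $\theta=C2^i(\log n)/n$.

We apply \cite[Theorem 2.7]{ChenShao}. For a sum of $k$ centered variables with a dependency graph of bounded degree, $L^3$ norms at most $\theta$ and total variance $\sigma^2$, it bounds the Kolmogorov distance between the normalized sum and the standard Gaussian by $Ck\theta^3/\sigma^3$. In our case this is $O\big((2^i/n)\log^{3/2}n\big)$, which tends to zero.
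\end{proof}

\section{Proof of Theorem~\ref{thm: point}}\label{sec:point}\label{thm: point-sec}

Both bounds use the following consequence of Lemma~\ref{lma:infl}. Let $F$ be an observable of range $m$, let $r=\|x\|\ge10(\rho+m)$ with $\rho\ge1$, and let $Z$ be a bounded function of the labels in $B(x,\rho)$. Then
\begin{equation}\label{eq:local}
|\Cov(F,Z)|\le C_m\,r^{-2}\pi(\rho,r)\,\EE|Z|.
\end{equation}
To see this, resample the labels in $B(x,\rho)$, so that $\Cov(F,Z)=\EE[Z(F-F')]$. If $F\ne F'$, then the event of Lemma~\ref{lma:infl} occurs for some $e\in B(0,m)$. The union of these events is independent of $Z$, and \eqref{eq:local} follows.

\subsection{Proof of the lower bound}

Here we prove \eqref{eq:pointlow}. Let $r=\|e-f\|$ be large and $p_0\le1/6$. Write
\[
\eta_f\ind\{t_f<p_0\}=Z_0-Z_1,\qquad Z_0=\ind\{t_f<p_0\},\quad Z_1=\ind\{t_f<p_0,\ f\notin T\}.
\]
Condition on $t_e=p$ and on all other labels except $t_f$. If $e\parallel_pf$, then $\eta_e=\ind\{t_f\ge p\}$. Otherwise $\eta_e$ does not depend on $t_f$. The covariance of $\ind\{t_f\ge p\}$ and $Z_0$ is never positive, and it equals $-(1-p)p_0$ for $p\ge p_0$. By \eqref{eq:glue},
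\begin{equation}\label{eq:Z0}
\Cov(\eta_e,Z_0)\le-\frac{p_0}2\int_{W_r}\PP(e\parallel_pf)\,dp\le-cp_0\,r^{-2}\pi(r),
\end{equation}
with $c$ independent of $p_0$.

Next write $Z_1=\sum_\rho Z_{1,\rho}$, summing over $\rho\in\{1,2,4,\ldots\}$. Here $Z_{1,\rho}$ indicates that $t_f<p_0$ and that $\rho$ is the least dyadic radius for which a $t_f$-open path in $B(f,\rho)$ joins the endpoints of $f$. Such a path has at least $\max\{3,\rho/4\}$ edges, so counting paths gives
\[
\EE Z_{1,\rho}\le Cp_0^4\,2^{-\rho/4}.
\]
For $\rho\le r/20$, use \eqref{eq:local} and the bound $\pi(\rho,r)\le C\rho^2\pi(r)$. For larger $\rho$, use $|\Cov(\eta_e,Z_{1,\rho})|\le\EE Z_{1,\rho}$. We obtain
\[
|\Cov(\eta_e,Z_1)|\le Cp_0^4\,r^{-2}\pi(r),
\]
with $C$ independent of $p_0$. Together with \eqref{eq:Z0}, this proves \eqref{eq:pointlow} for small $p_0$. \qed

\subsection{Proof of the upper bound}

To prove \eqref{eq:pointup}, we may assume that $r=\|x\|$ is large in terms of $m$. Fix a power of two $\rho_0\ge2m+8$. For $\rho\ge\rho_0$, define $G_x^\rho$ like $G_x$, but with each $\eta_e$ replaced by the indicator that no $t_e$-open path inside $B(x,\rho)$ joins the endpoints of $e$. Define $F^\rho$ in the same way around the origin. If $G_x^\rho\ne G_x$, then the event
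\[
U_\rho(x)=\bigcup_{e\in B(x,m)}A^{t_e}(e;2,\rho/2)
\]
occurs. This event depends only on the labels in $B(x,\rho)$, and by Lemma~\ref{lma:arms} it has probability at most $C_m\rho^{-2}$.

Let $R$ be a power of two in $(r/40,r/20]$. Since $F^R$ and $G_x^R$ are independent,
\begin{equation}\label{eq:three}
\Cov(F,G_x)=\Cov(F,G_x^R)+\Cov(F^R,G_x)+\Cov(F-F^R,\,G_x-G_x^R).
\end{equation}
The last term is at most $8\,\PP(U_R(0))\PP(U_R(x))\le C_mr^{-4}$ in absolute value, and $r^{-4}\le Cr^{-2}\pi(r)$.

For the first term, write $G_x^R$ as $G_x^{\rho_0}$ plus the sum of the increments $G_x^{\rho}-G_x^{\rho/2}$ over dyadic $\rho\in(\rho_0,R]$. Each increment is a function of the labels in $B(x,\rho)$, with $L^1$ norm at most $C_m\rho^{-2}$. Summing over dyadic $\rho\in[\rho_0,R]$ and using \eqref{eq:local} and \eqref{eq:apriori}, we find
\[
|\Cov(F,G_x^R)|\le C_mr^{-2}\sum_\rho\rho^{-2}\pi(\rho,r)\le C_mr^{-2}\pi(r)\sum_\rho\frac1{\rho^2\pi(\rho)}\le C_mr^{-2}\pi(r).
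\]
The second term of \eqref{eq:three} is bounded in the same way, with the roles of $0$ and $x$ exchanged. \qed

\makeatletter
\immediate\write\@auxout{\string\newlabel{thm: point}{{3}{}}}
\makeatother

\end{document}
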